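\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\Hs}{H_{\mathrm{sp}}}
\newcommand{\Es}{\mathbb{E}_{\mathrm{sp}}}
\newcommand{\Linf}{\mathrm{L}^{\infty}}
\newcommand{\Ltwo}{\mathrm{L}^{2}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\dens}{\overline{d}_\nu}
\DeclareMathOperator{\supp}{supp}

\title[Self-Stationary Means and the Erd\H{o}s Sumset Theorem]{A Decomposition Theorem for Self-Stationary Means and the Erd\H{o}s Sumset Theorem for Arbitrary Groups}
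\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05D10, 37A15; Secondary 43A07, 60B15.}

\begin{document}

\begin{abstract}
We prove a decomposition theorem for the $\Ltwo$-space of a mean on a cancellative semigroup that is stationary, on both sides, with respect to itself. Invariant means have this property, and so do the means defined by random walks.

The argument attaches two intertwining Hilbert--Schmidt operators to each function and computes their inner product.

As a consequence, the Erd\H{o}s sumset theorem extends from amenable groups to all countably infinite groups: every set that an irreducible random walk visits with positive density contains the product of two infinite sets.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Erd\H{o}s conjectured that every subset of $\N$ of positive upper density contains a sumset $B+C$ with $B$ and $C$ infinite. Moreira, Richter and Robertson \cite{MRR} proved this conjecture. They also showed that a subset of a countably infinite \emph{amenable} group contains a product $BC$ of two infinite sets if it has positive upper density along a two-sided F\o lner sequence.

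This leaves the question of what happens without amenability. The usual substitute for a F\o lner sequence is a random walk. For a probability measure $\nu$ on a countable semigroup $S$ and $A\subseteq S$ put
\[
 \dens(A):=\limsup_{|I|\to\infty}\frac1{|I|}\sum_{n\in I}\nu^{*n}(A),
\]
where $I$ runs through the finite intervals of $\N$. Does $\dens(A)>0$ force $A$ to contain a product of two infinite sets? As far as we know, this has been open even for the simple random walk on a free group. We show that the answer is yes for every random walk that does not concentrate on finite sets.

\medskip
Let us first look at the amenable case. Suppose that $m$ is a two-sided invariant mean on a group, $H=\Ltwo(m)$ and $f=\one_A$. One wants to choose the elements of $B$ and $C$ alternately, so one has to control the function $(x,y)\mapsto f(xy)$ in two regimes: $x$ is chosen before $y$, or after it. Each regime has its own iterated mean. Projecting $f(xy)$ onto $H\otimes H$ with respect to these means yields two kernels
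\[
 K_<f,\ K_>f\ \in\ H\otimes H .
\]
Both are Hilbert--Schmidt operators that intertwine a left with a right translation representation. By the spectral theorem, their ranges are generated by finite-dimensional invariant subspaces. The two kernels need not be equal, but they share an almost periodic part, and therefore their supports overlap. A greedy construction turns this overlap into a product set.

For a random walk, the translations are no longer unitary, and almost periodic functions no longer account for all the structure. On the free group over $\{a,b\}$, for instance, let $g(w)=\pm1$ according to the parity of the number of occurrences of $ab$ in the reduced word $w$. This function is as rigid as a character (Example \ref{ex:free}). However, its left translates are multiples of $g$ by functions of the initial letters of $w$, and not by scalars. The appropriate objects are thus modules over an algebra of boundary functions.

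\medskip
Edeko, Haase and Kreidler \cite{EHK} developed the structure theory of such modules for arbitrary groups. In their decomposition theorem, the structured part of a covariant representation is generated by the \emph{ranges of the intertwining Hilbert--Schmidt homomorphisms}. This description refers neither to F\o lner sets nor to separability, and it is the idea on which the present paper is built. We prove a variant of it for translations that need not be unitary or invertible, and for both regimes at once.

The means we allow are called \emph{self-stationary} (Definition \ref{def:ss}). A function $g\in H$ is called \emph{split} if $g(xy)$ is one and the same element of $H\otimes H$ in both regimes. In short, our structural result is the following (see Theorem \ref{thm:dec}).

\begin{thmA}
Let $m$ be a self-stationary mean on a cancellative semigroup. The split functions form a closed unital sublattice $\Hs$ of $H=\Ltwo(m)$. For every $f\in H$, it contains the ranges of $K_<f$ and of the transpose of $K_>f$, and
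\[
 \ip{K_<f}{K_>f}=\norm{\Es f}^2\ \ge\ \Bigl(\int f\Bigr)^2,
\]
where $\Es$ is the orthogonal projection onto $\Hs$.
\end{thmA}

From this we obtain the answer to the question above (see Theorem \ref{thm:prod} for a version that applies to all self-stationary means).

\begin{thmB}
Let $\nu$ be a probability measure on a countable semigroup $S$ such that $\dens(\{s\})=0$ for all $s\in S$. This holds, in particular, if $S$ is cancellative and $\supp\nu$ generates an infinite semigroup. Let $A\subseteq S$ satisfy $\dens(A)>0$. Then there are infinite sets $B,C\subseteq S$ with
\[
 BC\subseteq A .
\]
Moreover, for each $n\in\N$ there are infinite sets $B',C'\subseteq S$ and an $n$-element set $D\subseteq S$ with $B'DC'\subseteq A$.
\end{thmB}

Some consequences do not mention random walks at all. Call a subset $T$ of a group \emph{two-sided thick} if for each finite set $E$ there is $g$ with $EgE\subseteq T$. Call $A$ \emph{two-sided piecewise syndetic} if $FAF$ is two-sided thick for some finite set $F$.

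\begin{corC}
Each of the following sets contains a product of two infinite sets.
\begin{enumerate}
\item[(a)] At least one cell of any finite partition of an infinite group.
\item[(b)] Any two-sided piecewise syndetic subset of a countably infinite group.
\item[(c)] Any subset $A$ of a free group, or of a free semigroup, of finite rank $r\ge2$ such that
\[
 \limsup_{L\to\infty}\frac1L\sum_{l=1}^L\frac{|A\cap W_l|}{|W_l|}>0,
\]
where $W_l$ is the set of (reduced) words of length $l$.
\item[(d)] Any subset of an infinite cancellative semigroup to which some two-sided invariant mean assigns a positive value.
\end{enumerate}
\end{corC}

Assertion (d) contains the theorem of \cite{MRR}, on which our proof does not rely. Part I provides the means and the kernels, Part II proves Theorem A, and Part III contains the applications. Each part closes with notes on the literature.

\subsection*{Key Concepts}

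The two \emph{iterated means} on $S\times S$ are different in general, and so are the two kernels of a function. In the presence of non-commutativity one of them may be constant while the other is not. We therefore do not try to interchange limits for arbitrary functions. Instead we show that each kernel depends on its \emph{earlier} variable only through split functions, for which the interchange is allowed. The Hilbert--Schmidt property enters at exactly this point (Lemma \ref{lem:key}).

The second ingredient is the \emph{boundary algebra}. It contains the Radon--Nikodym derivatives of the left translations, and the split functions form a module over it. This module structure replaces the unitarity that is lost when one gives up invariance (Lemmas \ref{lem:boundary} and \ref{lem:invariant}).

\subsection*{Related Approaches and Further Questions}

Before \cite{MRR}, Di Nasso, Goldbring, Jin, Leth, Lupini and Mahlburg \cite{DGJLLM} had treated sets of Banach density greater than $1/2$. Host \cite{Host} gave a shorter, ergodic-theoretic proof of the theorem of \cite{MRR}. Kra, Moreira, Richter and Robertson \cite{KMRR1} found sums of $k$ infinite sets in dense subsets of $\N$, and their survey \cite{KMRR2} describes the problems in this area. Later work includes ordered products in certain amenable groups \cite{CM} and infinite configurations in general abelian groups \cite{AJS,LS}. The density theorems in these papers use invariant means or F\o lner sequences.

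Our results concern two infinite factors. We do not prove that the middle factor $D$ in Theorem B can be taken infinite. To our knowledge this is open for general amenable groups as well.

\subsection*{Notation and Terminology}

All functions are real-valued. A \emph{mean} on a set $S$ is a positive linear functional $m$ on $\ell^\infty(S)$ with $m(\one)=1$. We write $m_x\,\varphi(x)$ for $m(\varphi)$ and $m(A)$ for $m(\one_A)$. We regard $m$ also as a Baire probability measure on the Stone--\v{C}ech compactification $\beta S$, with integral $g\mapsto\int g$ and Lebesgue spaces $\mathrm{L}^p(m)$. The image of $\ell^\infty(S)$ is dense in $\Ltwo(m)$, but it may be smaller than $\Linf(m)$. The symbols $\ip{\cdot}{\cdot}$ and $\norm{\cdot}$ always refer to a Hilbert space.

\part{Self-Stationary Means and Hilbert--Schmidt Kernels}

In this part we isolate the property that invariant means and random walks have in common, and we introduce the two kernels. Throughout Parts I and II, $S$ is a cancellative semigroup of arbitrary cardinality.

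\section{Means on Semigroups}

\subsection{Self-Stationarity}

For $s\in S$ and $f\in\ell^\infty(S)$ let
\[
 L_sf(x):=f(sx),\qquad R_sf(x):=f(xs).
\]
Then $L_{xy}=L_yL_x$. Suppose that a mean $m$ on $S$ satisfies:
\begin{enumerate}
\item[(S1)] For each $s\in S$ there is $c_s>0$ such that $m(L_sf)\le c_s\,m(f)$ and $m(R_sf)\le c_s\,m(f)$ whenever $0\le f\in\ell^\infty(S)$.
\end{enumerate}
Then the continuous extensions of the translations to $\beta S$ push $m$ forward to measures with bounded densities. Hence $L_s$ and $R_s$ extend to bounded operators on $\Ltwo(m)$ which are multiplicative contractions on $\Linf(m)$. We put $\rho_s:=L_s^*\one$, so that $0\le\rho_s\le c_s$ and $\int L_sg=\int g\rho_s$.

\begin{definition}\label{def:ss}
A mean $m$ on $S$ is \textbf{self-stationary} if it satisfies (S1) and
\begin{enumerate}
\item[(S2)] $\displaystyle m_s\int L_sg=\int g=m_s\int R_sg$\quad for all $g\in\Linf(m)$.
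\end{enumerate}
\end{definition}

\begin{remark}
The definition is unchanged if $S$ is replaced by its opposite semigroup. This replacement interchanges left and right in everything below, and we invoke it with the words ``by symmetry''.
\end{remark}

Every two-sided invariant mean is self-stationary, with $c_s=1$.

\subsection{Random Walks}

Let $S$ be countable and let $\nu$ be a probability measure whose support generates $S$ as a semigroup. Choose intervals $I_N\subseteq\N$ with $|I_N|\to\infty$ and a free ultrafilter $\mathcal U$ on $\N$. We call
\[
 m(f):=\lim_{N\to\mathcal U}\frac1{|I_N|}\sum_{n\in I_N}\sum_{s\in S}\nu^{*n}(s)f(s)
\]
a \textbf{$\nu$-mean}. For each $A\subseteq S$ there is a $\nu$-mean with $m(A)=\dens(A)$.

\begin{proposition}\label{prop:walk}
Every $\nu$-mean $m$ is self-stationary. If $S$ is infinite, then $m$ vanishes on finite sets.
\end{proposition}

\begin{proof}
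Fix $n\in\N$ and $f\in\ell^\infty(S)$. The series $\sum_s\nu^{*n}(s)L_sf$ converges uniformly, and its integral against $\nu^{*k}$ is the integral of $f$ against $\nu^{*(n+k)}$. Since $|I_N|\to\infty$, we get
\begin{equation}\label{eq:stat}
 \sum_{s\in S}\nu^{*n}(s)\,m(L_sf)=m(f).
\end{equation}
Each $s$ satisfies $\nu^{*n}(s)>0$ for some $n$, so the left half of (S1) follows. Moreover, \eqref{eq:stat} says that $\sum_s\nu^{*n}(s)\rho_s=\one$. Given $g\in\Linf(m)$, the bounded function $h(s):=\int L_sg$ therefore has integral $\int g$ against every $\nu^{*n}$. Hence $m(h)=\int g$, which is the left half of (S2). The right halves follow by symmetry.

Suppose that some point has positive mass, and let $M$ be the finite set of points of maximal mass. Apply \eqref{eq:stat} with $n=1$ to $f=\one_{\{x\}}$, where $x\in M$. The equation $sy=x$ has at most one solution $y$. So for each $s\in\supp\nu$ it must have a solution in $M$. Thus $M\subseteq sM$, and so $sM=M$. It follows that $Sx\subseteq M$, and $S$ is finite by cancellation.
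\end{proof}

\section{The Two Kernels}

From now until the end of Part II, $m$ is a self-stationary mean on $S$ and $H:=\Ltwo(m)$.

\subsection{Iterated Means}

On $S\times S$ we consider the means
\[
 m_<(F):=m_x\,m_y\,F(x,y),\qquad m_>(F):=m_y\,m_x\,F(x,y).
\]
For $\sigma\in\{<,>\}$ let $H_\sigma:=\Ltwo(m_\sigma)$. Both means take the value $m(u)m(v)$ at $u\otimes v$. Hence the canonical map $\beta(S\times S)\to\beta S\times\beta S$ carries both of them to the product measure, and
\[
 H\otimes H=\Ltwo(m\otimes m)
\]
is a closed unital sublattice of $H_<$ as well as of $H_>$. The orthogonal projection $P_\sigma\colon H_\sigma\to H\otimes H$ is a conditional expectation. In particular, it is positive and contractive for the supremum norm.

We identify $K\in H\otimes H$ with a Hilbert--Schmidt operator on $H$. This operator and its transpose are given by
\[
 \ip{Kv}{u}=\ip{K}{u\otimes v}=\ip{K^tu}{v}\qquad(u,v\in H).
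\]
For bounded operators $U,V$ on $H$, the kernel $(U\otimes V)K$ corresponds to the operator $UKV^*$.

By (S2), the function $\Delta f(x,y):=f(xy)$ satisfies $m_\sigma(\Delta f)=m(f)$. So multiplication induces measure-preserving maps $(\beta(S\times S),m_\sigma)\to(\beta S,m)$. Their Koopman operators
\[
 \Delta_\sigma\colon H\to H_\sigma
\]
are isometric lattice homomorphisms, and $\Delta_\sigma(fg)=\Delta_\sigma f\cdot\Delta_\sigma g$ for $f\in\Linf(m)$ and $g\in H$.

\begin{definition}
The \textbf{kernels} of $f\in H$ are $K_\sigma f:=P_\sigma\Delta_\sigma f\in H\otimes H$, where $\sigma\in\{<,>\}$.
\end{definition}

The first lemma computes the associated operators.

\begin{lemma}\label{lem:formula}
Let $u,v\in H$. The following identities hold in $H$, and their right-hand sides are bounded functions on $S$.
\begin{enumerate}
\item[(i)] For $F\in\ell^\infty(S\times S)$,
\[
 (P_<F)v=\bigl[x\mapsto\ip{F(x,\cdot)}{v}\bigr],\qquad (P_>F)^tu=\bigl[y\mapsto\ip{F(\cdot,y)}{u}\bigr].
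\]
\item[(ii)] For $f\in\Linf(m)$,
\[
 (K_<f)v=\bigl[x\mapsto\ip{L_xf}{v}\bigr],\qquad (K_>f)^tu=\bigl[y\mapsto\ip{R_yf}{u}\bigr].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry we need only prove the first identity of each pair.

(i) For $w,v\in\ell^\infty(S)$ we have
\[
 m_x\,w(x)\ip{F(x,\cdot)}{v}=m_<(F\cdot(w\otimes v))=\ip{P_<F}{w\otimes v}.
\]
The outer terms are continuous in $v\in H$, and the claim follows.

(ii) For $f\in\ell^\infty(S)$ this is (i). In general choose $f_n\in\ell^\infty(S)$ with $f_n\to f$ in $H$. By the Cauchy--Schwarz inequality and (S2),
\[
 m_x\ip{L_x(f-f_n)}{v}^2\le\norm v^2\,m_x\int L_x\bigl((f-f_n)^2\bigr)=\norm v^2\norm{f-f_n}^2 .
\]
So both sides of the identity pass to the limit.
\end{proof}

\subsection{Intertwining Relations}

\begin{lemma}\label{lem:inter}
Let $s\in S$, $f\in H$ and $\sigma\in\{<,>\}$.
\begin{enumerate}
\item[(i)] $K_\sigma L_sf=(L_s\otimes\Id)K_\sigma f$.
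\item[(ii)] The operator $K=K_\sigma f$ is \textbf{intertwining}, that is, $R_sK=KL_s^*$.
\item[(iii)] If $f\in\ell^\infty(S)$ and $F_s(x,y):=f(xsy)$, then $P_\sigma F_s=(R_s\otimes\Id)K_\sigma f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U\in\{L_s,R_s\}$ and $F\in\ell^\infty(S\times S)$. We let $U\otimes\Id$ and $\Id\otimes U$ act on $F$ by translating the first and the second variable, respectively. Lemma \ref{lem:formula}(i) gives
\[
 \bigl(P_<(U\otimes\Id)F\bigr)v=U(P_<F)v,\qquad \bigl(P_<(\Id\otimes U)F\bigr)v=(P_<F)U^*v .
\]
So $P_<$ commutes with $U\otimes\Id$ and $\Id\otimes U$, and by symmetry so does $P_>$. For $f\in\ell^\infty(S)$, associativity means that
\[
 \Delta L_sf=(L_s\otimes\Id)\Delta f,\qquad (R_s\otimes\Id)\Delta f=F_s=(\Id\otimes L_s)\Delta f .
\]
Applying $P_\sigma$ proves all three assertions for such $f$. Assertions (i) and (ii) extend to $H$ by continuity.
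\end{proof}

The next observation will repeatedly upgrade a weak identity to a strong one.

\begin{lemma}\label{lem:norm}
Let $g\in H$ and $\Phi\in H\otimes H$ with $\norm g=\norm\Phi$. If $K_\sigma g=\Phi$ or $K_\sigma^*\Phi=g$, then $\Delta_\sigma g=\Phi$.
\end{lemma}

\begin{proof}
In either case $\ip{\Delta_\sigma g}{\Phi}=\ip{K_\sigma g}{\Phi}=\norm\Phi^2$. Since also $\norm{\Delta_\sigma g}=\norm\Phi$, we get $\norm{\Delta_\sigma g-\Phi}=0$.
\end{proof}

\section*{Notes and Comments}

Densities defined by random walks, and the associated stationary systems, were brought into ergodic Ramsey theory by Furstenberg and Glasner \cite{FG}. Bj\"orklund and Fish \cite{BF} used them to study products of two sets that are both large. The problem considered here goes in the opposite direction, since one large set is given and has to contain a product.

Restricted to $\ell^\infty(S)$, condition (S2) says that $m$ is idempotent for both Arens products on $\ell^\infty(S)^*$. We need it on all of $\Linf(m)$, because the kernels are only measurable. Working with these non-separable spaces directly, by means of Markov embeddings and conditional expectations, follows the practice of \cite{EFHN,EHK}.

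\part{Split Functions and the Decomposition Theorem}

We now identify the part of $H$ on which the two iterated means agree, and show that it governs the interaction of the two kernels.

\section{Split Functions}

\subsection{Definition and Examples}

\begin{definition}
A function $g\in H$ is \textbf{split} if there is $\Phi\in H\otimes H$ with $\Delta_<g=\Phi$ in $H_<$ and $\Delta_>g=\Phi$ in $H_>$. We then write $\Delta g:=\Phi$. The space of split functions is denoted by $\Hs$. The \textbf{(left) boundary algebra} is
\[
 \mathbb A:=\{\varphi\in\Hs\cap\Linf(m)\mid\Delta\varphi=\varphi\otimes\one\}.
\]
\end{definition}

The maps $\Delta_\sigma$ are isometric lattice homomorphisms, so $\Hs$ is a closed unital sublattice of $H$. The orthogonal projection $\Es$ onto $\Hs$ is therefore a conditional expectation \cite[Chap.~13]{EFHN}. In particular, it maps $\Linf(m)$ into itself. By multiplicativity, $\Hs$ is an $\mathbb A$-module, with
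\begin{equation}\label{eq:module}
 \Delta(\varphi g)=(\varphi\otimes\one)\,\Delta g\qquad(\varphi\in\mathbb A,\ g\in\Hs).
\end{equation}

\begin{example}\label{ex:free}
The matrix coefficients of finite-dimensional orthogonal representations of $S$ are split.

Now let $S$ be the free group over $\{a,b\}$, and let $m$ be a $\nu$-mean for the simple random walk. Functions of the first $k$ letters of a reduced word belong to $\mathbb A$. The function $g$ from the Introduction is split as well. Indeed, more than $k$ letters cancel in $xy$ with probability at most $3^{-k}$ under either iterated mean. Outside this event, $g(xy)$ equals $g(x)g(y)$ times a sign that depends only on the last $k+1$ letters of $x$ and the first $k+1$ letters of $y$.
\end{example}

\subsection{The Module Structure}

The operators $L_s^*$ are not isometric, but their distortion lies in the boundary algebra.

\begin{lemma}\label{lem:boundary}
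Let $s\in S$. Then $\rho_s$ and $q_s:=L_s\rho_s$ belong to $\mathbb A$, and $L_sL_s^*$ is multiplication by $q_s$.
\end{lemma}

\begin{proof}
Taking adjoints in Lemma \ref{lem:inter}(i) gives
\begin{equation}\label{eq:adj}
 K_\sigma^*(L_s^*\otimes\Id)=L_s^*K_\sigma^* .
\end{equation}
Evaluating at $\one\otimes\one$ yields $K_\sigma^*(\rho_s\otimes\one)=\rho_s$. By Lemma \ref{lem:norm}, $\rho_s\in\mathbb A$. Next, Lemma \ref{lem:inter}(i) gives $K_\sigma q_s=(L_s\otimes\Id)(\rho_s\otimes\one)=q_s\otimes\one$. By Lemma \ref{lem:norm} again, $q_s\in\mathbb A$.

Let $u\in\ell^\infty(S)$. By left cancellation there is $w\in\ell^\infty(S)$ with $L_sw=u$. For $f\in\ell^\infty(S)$ we have $\ip{u}{L_sf}=\int L_s(wf)=\ip{\rho_sw}{f}$. Hence $L_s^*u=\rho_sw$ and $L_sL_s^*u=q_su$.
\end{proof}

\begin{lemma}\label{lem:invariant}
The space $\Hs$ is invariant under $L_s^*$ and $R_s^*$ for every $s\in S$.
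\end{lemma}

\begin{proof}
By symmetry it suffices to treat $L_s^*$. Let $g\in\Hs$ and put $\Psi:=(L_s^*\otimes\Id)\Delta g$. Since $K_\sigma^*\Delta g=g$, equation \eqref{eq:adj} shows that $K_\sigma^*\Psi=L_s^*g$ for both values of $\sigma$. By Lemma \ref{lem:boundary} and \eqref{eq:module},
\[
 \norm\Psi^2=\ip{(q_s\otimes\one)\Delta g}{\Delta g}=\ip{\Delta(q_sg)}{\Delta g}=\ip{q_sg}{g}=\norm{L_s^*g}^2 .
\]
Lemma \ref{lem:norm} now gives $\Delta_\sigma L_s^*g=\Psi$ for both values of $\sigma$.
\end{proof}

\section{The Decomposition Theorem}

\subsection{Ranges of Intertwining Kernels}

The following lemma is the core of the paper. Its first step uses only that the kernel is bounded, Hilbert--Schmidt and intertwining.

\begin{lemma}[Key Lemma]\label{lem:key}
For every $f\in H$, the ranges of $K_<f$ and of $(K_>f)^t$ are contained in $\Hs$.
\end{lemma}

\begin{proof}
By symmetry and continuity it suffices to show that $\alpha:=Kv$ is split, where $K:=K_<f$ and $f,v\in\ell^\infty(S)$. Define a bounded operator $T$ on $H$ by
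\[
 Tg:=(K_<g)v .
\]
For $g\in\ell^\infty(S)$, Lemma \ref{lem:formula} identifies $Tg$ with the bounded function $y\mapsto\ip{L_yg}{v}$. In particular we may regard $\alpha=Tf$ as an element of $\ell^\infty(S)$. We show that both $\Delta_>\alpha$ and $\Delta_<\alpha$ are equal to
\[
 \Phi:=(\Id\otimes T)K\in H\otimes H .
\]

\emph{Step 1: $\Delta_>\alpha=\Phi$.} Let $K'=\sum_{r=1}^na_r\otimes g_r$ with $a_r,g_r\in\ell^\infty(S)$, and put $Q:=K-K'$. This is a bounded kernel. For $y\in S$, the intertwining relation and the definition of $T$ give
\[
 R_y\alpha=KL_y^*v,\qquad \sum_{r}(Tg_r)(y)\,a_r=K'L_y^*v .
\]
Consequently, in $H_>$,
\begin{equation}\label{eq:err}
 \norm{\Delta_>\alpha-(\Id\otimes T)K'}^2=m_y\,\norm{QL_y^*v}^2 .
\end{equation}
The norms $\norm{L_y^*v}$ may be unbounded in $y$, so we estimate the right-hand side through the kernel. Let
\[
 \kappa:=\int Q(\xi,\cdot)^2\,\mathrm dm(\xi)\in\Linf(m).
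\]
For fixed $y$ and almost every $\xi\in\beta S$,
\[
 \bigl((QL_y^*v)(\xi)\bigr)^2=\ip{L_yQ(\xi,\cdot)}{v}^2\le\norm v^2\int Q(\xi,\cdot)^2\rho_y .
\]
Integrating over $\xi$ with Fubini's theorem gives $\norm{QL_y^*v}^2\le\norm v^2\int L_y\kappa$. By (S2), the right-hand side of \eqref{eq:err} is therefore at most
\[
 \norm v^2\int\kappa=\norm v^2\,\norm{K-K'}^2 .
\]
Now let the finite-rank kernels $K'$ tend to $K$ in the Hilbert--Schmidt norm. Then $(\Id\otimes T)K'\to\Phi$, and Step 1 is proved.

\emph{Step 2: $\Delta_<\alpha=\Phi$.} For $x,y\in S$ we have $\alpha(xy)=\ip{L_yL_xf}{v}=(TL_xf)(y)$. Let $u,w\in\ell^\infty(S)$. Then, by Lemma \ref{lem:formula},
\begin{align*}
 \ip{K_<\alpha}{u\otimes w}&=m_x\,u(x)\ip{TL_xf}{w}=m_x\,u(x)\ip{L_xf}{T^*w}\\
 &=\ip{K}{u\otimes T^*w}=\ip{\Phi}{u\otimes w}.
\end{align*}
Hence $K_<\alpha=\Phi$. By Step 1, $\norm\Phi=\norm{\Delta_>\alpha}=\norm\alpha$. So Lemma \ref{lem:norm} applies and gives $\Delta_<\alpha=\Phi$.
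\end{proof}

\subsection{Main Theorem}

\begin{theorem}[Decomposition Theorem]\label{thm:dec}
Let $m$ be a self-stationary mean on a cancellative semigroup. Then the decomposition $H=\Hs\oplus\Hs^\perp$ has the following properties.
\begin{enumerate}
\item[(i)] If $f\in H$, then $K_<f\in\Hs\otimes H$ and $K_>f\in H\otimes\Hs$.
\item[(ii)] If $f\in\Hs^\perp$, then $K_<f\perp H\otimes\Hs$ and $K_>f\perp\Hs\otimes H$.
\item[(iii)] For all $f\in H$,
\[
 \ip{K_<f}{K_>f}=\norm{\Es f}^2\ge\Bigl(\int f\Bigr)^2 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(i) is a reformulation of Lemma \ref{lem:key}.

(ii) As $\Es$ preserves $\Linf(m)$, the bounded elements are dense in $\Hs^\perp$. So we may suppose that $f\in\Linf(m)$. Let $g\in\Hs$. By Lemma \ref{lem:formula}(ii), $(K_<f)g$ is the function $x\mapsto\ip{f}{L_x^*g}$, which vanishes by Lemma \ref{lem:invariant}. This proves the first assertion. The second follows by symmetry.

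(iii) Write $f=f_0+f_1$ with $f_0:=\Es f$. By (i) and (ii),
\[
 \ip{K_<f_1}{K_>f}=0\qquad\text{and}\qquad\ip{K_<f_0}{K_>f_1}=0 .
\]
Hence
\[
 \ip{K_<f}{K_>f}=\ip{K_<f_0}{K_>f_0}=\norm{\Delta f_0}^2=\norm{f_0}^2 .
\]
Finally, $\norm{f_0}^2\ge(\int f)^2$ because $\one\in\Hs$.
\end{proof}

\section*{Notes and Comments}

Lemma \ref{lem:key} is modelled on the description of the discrete spectrum part in \cite{EHK} as the order-closed sum of the ranges of intertwining Hilbert--Schmidt homomorphisms. There, the spectral theorem produces \emph{invariant} submodules of finite rank. Here the action need not be invertible, and we use only approximation by kernels of finite rank. For this reason the theorem of \cite{EHK} serves as our model and is not applied as a black box. A Furstenberg--Zimmer theory for stationary actions, also based on \cite{EHK}, is due to Edeko \cite{Ede}.

In \cite{MRR}, the function $\one_A$ is decomposed twice, once into a Besicovitch almost periodic part and a remainder, and once into a compact and a weakly mixing part. The proof then depends on a positive correlation between the two structured parts. Theorem \ref{thm:dec}(iii) is our counterpart of this step, with split functions in place of almost periodic ones.

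\part{The Erd\H{o}s Sumset Theorem}

It remains to convert the overlap of the two kernels into product sets, and to construct suitable means in the situations of Corollary C.

\section{From Kernels to Product Sets}

Let $m$ be a self-stationary mean on a cancellative semigroup $S$. We fix a map $\pi$ on $S$ all of whose fibres are $m$-null. If $m$ vanishes on finite sets, then $\pi$ may be the identity.

\subsection{The Greedy Construction}

For $F\colon S\times S\to\{0,1\}$ put
\[
 J(F):=\ip{P_<F}{P_>F}.
\]

\begin{proposition}\label{prop:greedy}
If $J(F)>0$, then there are sets $B,C\subseteq S$ such that $\pi(B)$ and $\pi(C)$ are infinite and $F=1$ on $B\times C$.
\end{proposition}

\begin{proof}
For $U,V\subseteq S$ define
\[
 \Theta_{U,V}:=(\one_U\otimes\one_V)\cdot P_<F\cdot P_>F\ \ge0 .
\]
Call $(U,V)$ \emph{good} if $\Theta_{U,V}\neq0$. By hypothesis $(S,S)$ is good. For $b,c\in S$ let
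\[
 V_b:=\{y\in V\mid F(b,y)=1\},\qquad U^c:=\{x\in U\mid F(x,c)=1\}.
\]

We claim that if $(U,V)$ is good, then the set of all $b\in U$ for which $(U,V_b)$ is good has positive mean. To see this, put $\psi:=\Theta_{U,V}^{\,t}\one$. Then $\psi\ge0$ and $\psi\ne0$, and the integral of $\Theta_{U,V_b}$ equals $\ip{F(b,\cdot)}{\psi}$. Since $0\le\Theta_{U,V}\le(\one_U\otimes\one)P_<F$, Lemma \ref{lem:formula}(i) gives
\[
 m_b\,\one_U(b)\ip{F(b,\cdot)}{\psi}=\ip{P_<F}{\one_U\otimes\psi}\ge\ip{\Theta_{U,V}}{\one\otimes\psi}=\norm\psi^2>0 .
\]
This proves the claim. By symmetry, the set of all $c\in V$ for which $(U^c,V)$ is good has positive mean as well.

Start with $(U,V)=(S,S)$ and choose $b_1,c_1,b_2,c_2,\dots$ in this order. Take $b_i\in U$ such that $(U,V_{b_i})$ is good, and replace $V$ by $V_{b_i}$. Then take $c_i\in V$ such that $(U^{c_i},V)$ is good, and replace $U$ by $U^{c_i}$. Each choice is made from a set of positive mean, so we can avoid the $\pi$-fibres of all earlier choices. Whichever of $b_i$ and $c_j$ is chosen later lies in a set that has already been restricted by the other. Hence $F(b_i,c_j)=1$ for all $i,j$.
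\end{proof}

\subsection{The Product Set Theorem}

\begin{theorem}\label{thm:prod}
Let $m$ be a self-stationary mean on a cancellative semigroup $S$, let $\pi$ be a map on $S$ with $m$-null fibres, and let $A\subseteq S$ satisfy $m(A)>0$.
\begin{enumerate}
\item[(i)] There are $B,C\subseteq S$ such that $\pi(B),\pi(C)$ are infinite and $BC\subseteq A$.
\item[(ii)] For each $n\in\N$ there are $B,C,D\subseteq S$ such that $\pi(B),\pi(C)$ are infinite, $|\pi(D)|=n$ and $BDC\subseteq A$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $f:=\one_A$ and $\delta:=m(A)$. By Theorem \ref{thm:dec}, $J(\Delta f)\ge\delta^2$. So (i) follows from Proposition \ref{prop:greedy}.

For (ii) let $F_d(x,y):=f(xdy)$, and put $\varphi:=(K_<f\cdot K_>f)\one\in\Linf(m)$. By Lemma \ref{lem:inter}(iii), $J(F_d)=\int R_d\varphi$. Hence, by (S2),
\[
 m_d\,J(F_d)=\int\varphi=J(\Delta f)\ge\delta^2 .
\]
Thus the set of all $d$ with $J(F_d)\ge\delta^2/2$ has positive mean. Choose $N\ge2n/\delta^2$ elements $d_1,\dots,d_N$ of this set with distinct images under $\pi$.

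The formula
\[
 \lambda(E\times E'):=\ip{P_<\one_E}{P_>\one_{E'}}\qquad(E,E'\subseteq S\times S)
\]
is non-negative and additive in each argument. It therefore defines a finitely additive probability measure on the algebra generated by the rectangles. Let $E_i$ be the support of $F_{d_i}$ and $Z_i:=E_i\times E_i$. Then
\[
 \sum_{i=1}^N\lambda(Z_i)=\sum_{i=1}^NJ(F_{d_i})\ge n .
\]
So some $n$ of the sets $Z_i$ have an intersection of positive measure. Let $D$ consist of the corresponding elements $d_i$. The measure of that intersection is $J\bigl(\prod_{d\in D}F_d\bigr)$, and Proposition \ref{prop:greedy} completes the proof.
\end{proof}

\section{Applications}

\subsection{Random Walks on Arbitrary Semigroups}

\begin{proof}[Proof of Theorem B]
If $S$ is cancellative and $\supp\nu$ generates an infinite semigroup, apply Proposition \ref{prop:walk} to that semigroup. It shows that $\dens(\{s\})=0$ for all $s$.

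Now let $S$ and $\nu$ be as in the theorem. Let $\widetilde S$ be the free semigroup over the alphabet $\supp\nu$, and let $\pi\colon\widetilde S\to S$ be the evaluation homomorphism. Denote by $\tilde\nu$ the measure $\nu$ viewed on the words of length one. Then $\pi$ maps $\tilde\nu^{*n}$ to $\nu^{*n}$. Choose a $\tilde\nu$-mean $m$ on $\widetilde S$ with
\[
 m(\pi^{-1}A)=\dens(A)>0 .
\]
The semigroup $\widetilde S$ is cancellative, $m$ is self-stationary by Proposition \ref{prop:walk}, and the fibres of $\pi$ are $m$-null by hypothesis. Apply Theorem \ref{thm:prod} to $\pi^{-1}A$ and take images under $\pi$.
\end{proof}

\subsection{Partitions, Syndetic Sets and Free Groups}

\begin{proof}[Proof of Corollary C]
(a) Take a countably infinite subgroup and a probability measure $\nu$ whose support is this subgroup. Some cell has positive $\dens$, so Theorem B applies.

(b) Let $G=\{h_1,h_2,\dots\}$, and let $T:=FAF$ be two-sided thick with $F$ finite. We choose elements $g_N$ recursively. Let $E_N$ be the finite set of all products of at most $2^{N+1}$ factors from $\{g_j,h_j\mid j<N\}$, including the empty product. Pick $g_N$ with $E_Ng_NE_N\subseteq T$. Put
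\[
 \nu:=\sum_{N\ge1}2^{-N-1}(\delta_{g_N}+\delta_{h_N}).
\]
Think of a step of the walk as the choice of a level $N$, with probability $2^{-N}$, followed by a fair choice between $g_N$ and $h_N$.

Let $2^N<n\le2^{N+1}$. Consider the event that one of the first $n$ steps chooses level $N$ and then $g_N$, while all the others have level less than $N$. On this event the walk lies in $T$ at time $n$. Hence
\[
 \nu^{*n}(T)\ge n\,2^{-N-1}(1-2^{1-N})^{n-1}\ge\tfrac12(1-2^{1-N})^{2^{N+1}},
\]
and the last expression tends to $\frac12e^{-4}$. So there is a $\nu$-mean $m$ with $m(T)>0$. Then $m(sAt)>0$ for some $s,t\in F$. Since $\nu$ has full support, (S1) holds on all of $G$ and gives $m(A)>0$. Now apply Theorem \ref{thm:prod}.

(c) For the free semigroup, apply Theorem B to the uniform measure on the generators. For the free group, let $(X_n)$ be the simple random walk, with step distribution $\nu$. Conditionally on $|X_n|=l$, the element $X_n$ is uniformly distributed on $W_l$.

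The length $|X_n|$ changes by one at each step, and $|X_n|/n\to(r-1)/r\ge1/2$ almost surely. So for large $L$, with probability at least $1/2$, the length takes all values $1,\dots,L$ by time $3L$. Therefore
\[
 \sum_{n=1}^{3L}\nu^{*n}(A)\ge\sum_{l=1}^L\frac{|A\cap W_l|}{|W_l|}\sum_{n=1}^{3L}\mathbb P(|X_n|=l)\ge\frac12\sum_{l=1}^L\frac{|A\cap W_l|}{|W_l|}.
\]
Hence $\dens(A)>0$, and Theorem B applies.

(d) A two-sided invariant mean $m$ is self-stationary. For each $x$, all points of the infinite set $Sx$ have the same mass as $x$, so $m$ vanishes on finite sets. Apply Theorem \ref{thm:prod}.
\end{proof}

The two-sided hypothesis in Corollary C(b) cannot be replaced by a one-sided one.

\begin{example}
In the free group over $\{a,b\}$ let $g_n:=a^{3n}b^{3n}$ and
\[
 A:=\{wg_n\mid n\in\{10,10^2,\dots\},\ |w|\le n\}.
\]
This set contains a right translate of every finite set. Fix $c\neq e$, and suppose that both $x=wg_n$ and $xc$ lie in $A$.

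The length of $x$ is between $5n$ and $7n$. For large $n$ this forces $xc=w'g_n$ with the same $n$ and $|w'|\le n$. Then $c=g_n^{-1}w^{-1}w'g_n$ with $w\ne w'$, and this word has length greater than $6n$. Hence only finitely many $x\in A$ satisfy $xc\in A$. It follows that $A$ contains no product $BC$ with $B$ infinite and $|C|\ge2$.
\end{example}

\section*{Notes and Comments}

The alternating selection in Proposition \ref{prop:greedy} is in the spirit of Bergelson's intersectivity lemma \cite{Ber} and of its use in \cite{DGJLLM,MRR,Host}. Building a random walk from rare, widely separated steps, as in the proof of Corollary C(b), is a device of Kaimanovich and Vershik \cite{KV}. The role of a unique step of maximal level is familiar from the work of Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV}.

If the group has an infinite abelian subgroup, then Corollary C(a) follows from Hindman's theorem. In general, Hindman's theorem only yields products of a sequence $(x_i)$ taken in increasing order of the indices, and these need not contain a set $BC$. In a free semigroup over $\{x_1,x_2,\dots\}$, for example, only finitely many words $b$ make $bc$ an increasing word for a given $c$. Corollary C(a) also covers groups without infinite abelian subgroups, such as Tarski monsters.

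For $k$ infinite factors one would have to compare $k!$ iterated means. Theorem \ref{thm:dec} does this for $k=2$, and we leave the case $k\ge3$ open.

\end{document}
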